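\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\setlist[enumerate,1]{label=\textup{(\roman*)}}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rank}{rank}
\newcommand{\eps}{\varepsilon}

\title{Steinberg's Theorem without Complete Reducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
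Let $G$ be a connected reductive algebraic group over an algebraically closed field of characteristic $p>0$. We prove a tensor product theorem for arbitrary homomorphisms from a simple algebraic group to $G$, with no assumption of complete reducibility and no restriction on $p$. Each such homomorphism is canonically a commuting product of Frobenius twists of homomorphisms whose weights are bounded by an explicit constant, depending only on the root system of $G$. Consequently every semisimple subgroup of $G$ is a twisted diagonal subgroup of a member of one of finitely many algebraic families, with the same centraliser and the same parabolic overgroups. We also prove that, outside an explicit finite set of fields, every homomorphism to $G$ from a finite group of Lie type in characteristic $p$ extends to the corresponding algebraic group.
\end{abstract}

\maketitle

\section{Introduction and results}

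Let $G$ be a connected reductive algebraic group over an algebraically closed field $K$. In characteristic zero, $G$ has finitely many conjugacy classes of semisimple subgroups. In characteristic $p>0$ this fails for two reasons. First, a product of isomorphic simple groups has infinitely many diagonal subgroups, twisted by powers of the Frobenius map. Secondly, a semisimple subgroup need not be \emph{$G$-completely reducible} ($G$-cr): it may lie in a parabolic subgroup without lying in any of its Levi factors. Such subgroups are governed by non-abelian cohomology, and they can vary in continuous families.

For $G$ of exceptional type, describing the semisimple subgroups is the Main Problem of the survey \cite{LST}. Liebeck and Seitz \cite{LS96} treated large $p$, and Stewart \cite{StG2,StF4} studied $G_2$ and $F_4$. Litterick and Thomas classified the non-$G$-cr subgroups in good characteristic \cite{LT18}, and in bad characteristic those whose simple factors have rank at least $3$ \cite{LT}. In all this work, the interaction between twisting and cohomology is analysed case by case. For instance, the tables of \cite{LT} contain one family involving a field twist, of type $B_3$ in $E_8$, and its members turn out to be diagonal in a single non-$G$-cr subgroup $B_3^2$.

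We prove that this behaviour is general, for every $G$, every $p$ and subgroups of every rank. Apart from finitely many algebraic families, all semisimple subgroups arise by taking twisted diagonal subgroups.

Some definitions are needed. Let $X$ be a simply connected simple group over $K$, with weight lattice $\Lambda$ and standard Frobenius endomorphism $F$. For $\nu\in\Lambda\otimes\mathbb R$ let $\|\nu\|$ be the maximum of $|\langle\nu,\alpha^\vee\rangle|$ over the roots $\alpha$ of $X$. Put $\eps=1$ if $p=2$ and $X$ has type $C_n$ ($n\ge1$, so including $A_1$ and $B_2$), and $\eps=0$ otherwise.

The \emph{weights} of a homomorphism $\phi:X\to G$ are the weights of $X$ on $\Lie(G)$, and the \emph{height} $\hgt(\phi)$ is their largest norm. An integer $m\ge1$ is a \emph{gap} of $\phi$ if each weight of $\phi$ lies at distance less than $p^m/3$ from $p^{m+\eps}\Lambda$. A gap $m$ is \emph{proper} if $\hgt(\phi)\ge p^m/3$. We call $\phi$ \emph{elementary} if it is non-trivial and has no proper gap.

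Consider an expression
\begin{equation}\label{eq:fact}
\phi(x)=\psi_1(F^{m_1}(x))\,\psi_2(F^{m_2}(x))\cdots\psi_k(F^{m_k}(x)),\qquad 0\le m_1<\dots<m_k,
\end{equation}
where $k\ge 0$ and the $\psi_i:X\to G$ are elementary homomorphisms with pairwise commuting images. We call it \emph{admissible} if, whenever $m_i>0$, the product of the first $i-1$ terms has height less than $p^{m_i}/3$ and the weights of $\psi_i$ lie in $p^\eps\Lambda$.

Finally, let $\ell$ be the semisimple rank of $G$, which we assume is positive. Let $\kappa\le 6$ be the largest coefficient of a simple root in a root of $G$, and put
\[ N(G)=4\kappa(12\kappa+1)^{\ell-1}. \]

\begin{maintheorem}\label{thm:main}
Let $G$ be a connected reductive group in characteristic $p>0$, and let $X$ be simple and simply connected. Every homomorphism $\phi:X\to G$ has exactly one admissible expression \eqref{eq:fact}. Moreover:
\begin{enumerate}
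\item $k\cdot\rank X\le\ell$, and $\hgt(\psi_i)\le N(G)$ for each $i$;
\item the subgroups $\phi(X)$ and $\psi_1(X)\cdots\psi_k(X)$ have the same centraliser in $G$, stabilise the same subspaces of $\Lie(G)$, and lie in the same parabolic subgroups and Levi subgroups of $G$.
\end{enumerate}
\end{maintheorem}

The closest earlier result is due to Liebeck and Seitz \cite{LS03}. They extend Steinberg's tensor product theorem to homomorphisms with $G$-cr image in good characteristic, and in that setting they obtain restricted factors. Restricted factors are not available in general, since extensions can tie consecutive Frobenius twists together. Indeed, any bound in (i) must grow exponentially with $\ell$ (Example~\ref{ex:string}). Seitz \cite{Se97} proved a related factorisation for abstract homomorphisms over infinite perfect fields, with field embeddings in place of powers of $F$.

Define the \emph{height} of a semisimple subgroup $H\le G$ to be the maximum of $|\langle\nu,\alpha^\vee\rangle|$, over the weights $\nu$ of $H$ on $\Lie(G)$ and the roots $\alpha$ of $H$. Theorem~\ref{thm:main} then has the following form for subgroups.

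\begin{maincorollary}\label{cor:envelope}
Each semisimple subgroup $H$ of $G$ is a twisted diagonal subgroup of a canonical semisimple subgroup $\widehat H$ of height at most $N(G)$. We have $C_G(H)=C_G(\widehat H)$ and $N_G(H)\le N_G(\widehat H)$, and the two subgroups have the same parabolic and Levi overgroups. In particular, $H$ is $G$-cr if and only if $\widehat H$ is.
\end{maincorollary}

Here `twisted diagonal' means that each simple factor of $H$ is the image of a map \eqref{eq:fact}, and that the groups $\psi_i(X)$ arising from all these maps are the distinct simple factors of $\widehat H$.

Our next result says that classifying semisimple subgroups is a finite problem.

\begin{maincorollary}\label{cor:finite}
Up to conjugacy, the semisimple subgroups of $G$ of height at most $N(G)$ form finitely many families, each parametrised by an affine variety.

Moreover, for each $X$ there are finitely many affine varieties $Z_j$, given by explicit equations over $\mathbb F_p$, together with Levi subgroups $L_j$ acting on them and explicit sets $A_j$ of tuples of integers, such that the conjugacy classes of homomorphisms $X\to G$ are in bijection with
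\[ \bigsqcup_j\ \{L_j\text{-orbits on }Z_j\}\times A_j. \]
\end{maincorollary}

The number of orbits can be infinite: for $p=2$ the infinitely many classes of subgroups $D_4<E_7$ listed in \cite{LT} all have height $2$. We do not list the orbits, so Corollary~\ref{cor:finite} does not replace the tables of \cite{LT} or supply the missing ones. It shows that all twists, for factors of all ranks, are accounted for by finitely many orbit problems.

Following \cite{LT}, call a subgroup \emph{MR} if it is maximal among proper connected reductive subgroups.

\begin{maincorollary}\label{cor:MR}
If $G$ is simple then each MR subgroup of $G$ is either a Levi subgroup, or is semisimple of height at most $N(G)$. Thus the MR subgroups lie in finitely many algebraic families.
\end{maincorollary}

Our second theorem concerns finite subgroups. Let $\sigma=\theta F^a$ be a Steinberg endomorphism of $X$, where $a\ge1$ and $\theta$ is the identity, a graph automorphism, or a special isogeny with $\theta^2=F$. Thus the fixed-point group $X^\sigma$ may be untwisted, twisted, or of Suzuki or Ree type. For a simple group of classical type let $d$ be the dimension of its natural module, and for one of exceptional type let $d=248$. Let $d(G)$ be the largest of these numbers over the simple factors of $G$.

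\begin{maintheorem}\label{thm:lie}
Suppose that $a(p-1)\ge 40\,d(G)$. Then every homomorphism $\phi:X^\sigma\to G$ is the restriction of a homomorphism of algebraic groups $\hat\phi:X\to G$. One can choose the extensions so that $\phi\mapsto\hat\phi$ commutes with conjugation by $G$, and so that $\phi(X^\sigma)$ and $\hat\phi(X)$ have the same centraliser and the same parabolic and Levi overgroups.
\end{maintheorem}

For given $G$ the hypothesis excludes finitely many pairs $(p,a)$. The constant $40$ is not optimised, but it cannot be replaced by $1$ (Example~\ref{ex:band}). Seitz and Testerman \cite{ST} proved extension theorems for homomorphisms whose image lies in no proper parabolic subgroup, and \cite{LS03} has a version for $G$-cr images. For exceptional $G$, Liebeck and Seitz \cite{LS98} need a far smaller bound on the field to embed the finite group in a connected subgroup with the same invariant subspaces on $\Lie(G)$. They obtain a simple overgroup of the same type when $p$ is large enough. Theorem~\ref{thm:lie} assumes neither complete reducibility nor a lower bound on $p$.

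Combining Theorem~\ref{thm:lie} with \cite[Theorem 1]{LT} gives the following at once.

\begin{maincorollary}
Let $G$ be simple of exceptional type, let $\rank X\ge3$, and suppose that $a(p-1)\ge 9920$. If $S\le G$ is a non-$G$-cr homomorphic image of $X^\sigma$, then $p\in\{2,3\}$, and $S$ lies in a conjugate $H$ of a simple subgroup in the tables of \cite{LT}, with $C_G(S)=C_G(H)$.
\end{maincorollary}

\subsection*{Layout of the paper}
Sections~\ref{sec:notation} and \ref{sec:prelim} contain notation and preliminary results. Section~\ref{sec:split} shows that a homomorphism splits at each of its gaps, and Section~\ref{sec:bound} bounds the height of elementary homomorphisms. Theorem~\ref{thm:main} and Corollaries~\ref{cor:envelope}--\ref{cor:MR} follow in Section~\ref{sec:proof}; no classification of subgroups is used up to that point. Theorem~\ref{thm:lie} is proved in Section~\ref{sec:lie}, and Section~\ref{sec:examples} discusses sharpness.

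\section{Notation}\label{sec:notation}

\subsection{Groups and roots}
We regard $X$ and $G$ as split groups over $\mathbb F_p$. Fix a maximal torus $T$ of $X$, with root system $\Psi$ and Weyl group $W_X$, and let $B\ge T$ be the Borel subgroup corresponding to the negative roots. Root subgroups are written $U_\alpha=\{x_\alpha(t):t\in K\}$. The scheme-theoretic kernel of $F^m$ is $X_m$, and $X_mT$ and $X_mB$ are regarded as group schemes.

Given $\phi:X\to G$, choose a maximal torus $T_G\ge\phi(T)$ of $G$, with root system $\Phi$. Let $r$ be the restriction map from characters of $T_G$ to $\Lambda$, extended $\mathbb R$-linearly. The weights of $\phi$ are $0$ and the $r(\beta)$ for $\beta\in\Phi$. A Levi subgroup $L\ge T_G$ has root system $\Phi_L$ and Weyl group $W_L$.

\subsection{Norms and modules}
The norm $\|\cdot\|$ is $W_X$-invariant, and takes positive integer values on $\Lambda\setminus\{0\}$. Let $e$ be the largest norm of a root of $X$. Then $e=3$ for type $G_2$ and $e=2$ otherwise, so $ep^\eps\le4$. A root of $X$ can lie in $2\Lambda$ only if $X$ has type $C_n$.

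We write $V(\lambda)$, $W(\lambda)$ and $H^0(\lambda)$ for the irreducible, Weyl and induced $X$-modules of highest weight $\lambda$, and $K_\nu$ for the one-dimensional $B$-module of weight $\nu$. The twist of a module $M$ by an endomorphism $f$ is $M\circ f$, and $M^{[i]}=M\circ F^i$. The \emph{height} $\hgt(M)$ is the largest norm of a weight of $M$. It is unchanged by duality and subadditive on tensor products, and $\hgt(V(\lambda))=\|\lambda\|$. Modules are finite-dimensional unless otherwise indicated.

\section{Preliminary Results}\label{sec:prelim}

\subsection{Standard facts}
We use the following.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F:ad} For $L$ connected reductive, the kernel of $\Ad:L\to\GL(\Lie(L))$ is the scheme-theoretic centre $Z(L)$. A homomorphism from $X$ lifts uniquely through any central isogeny of semisimple groups. See \cite[Proposition 3.3.8, Exercise 6.5.2]{Con}.
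\item\label{F:affine} If $H\le\GL(V)$ is reductive and $\rho:X\to\GL(V)$ satisfies $\rho(B)\le H$, then $\rho(X)\le H$. Indeed, $\GL(V)/H$ is affine \cite{Ri}, so the induced map from the complete variety $X/B$ is constant.
\item\label{F:par} A parabolic subgroup $P$ is the stabiliser in $G$ of $\Lie(P)$, and a Levi subgroup is an intersection of two parabolic subgroups. So subgroups which stabilise the same subspaces of $\Lie(G)$ have the same parabolic and Levi overgroups.
\item\label{F:simple} The irreducible $X_m$-modules are the $V(\lambda)$ with $\lambda$ a $p^m$-restricted weight. The irreducible modules for $X_mT$, and for $X_mB$, are the $V(\lambda)\otimes K_{p^m\nu}$ with $\lambda$ as before and $\nu\in\Lambda$ \cite[II.3.15, II.9.6]{Jan}. The average of the weights of such a module is $p^m\nu$.
\end{enumerate}

\subsection{Modules of small height}

\begin{lemma}\label{lem:small}
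Let $m\ge1$, and let $M$ be an $X$-module.
\begin{enumerate}
\item If $\hgt(M)<p^m$ then $M^{X_m}=M^X$.
\item If $\hgt(M)<p^m/2$ then every $X_m$-submodule of $M$ is an $X$-submodule.
\item Any $X_mB$-module whose weights have norm less than $p^m$ is the restriction of an $X$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The $X$-submodule $M^{X_m}$ has its weights in $p^m\Lambda$, so they are all zero. Since $X$ is generated by conjugates of $T$, it acts trivially on this submodule.

(ii) The composition factors of $M$ are irreducible for $X_m$. So a non-zero $X_m$-submodule contains the image of a non-zero $X_m$-homomorphism $V(\lambda)\to M$, where $V(\lambda)$ is a composition factor of $M$. By (i) applied to $\Hom_K(V(\lambda),M)$, this is an $X$-homomorphism. Factor out its image and use induction.

(iii) For a composition factor $V(\lambda)\otimes K_{p^m\nu}$, averaging the weights gives $\|p^m\nu\|<p^m$, so $\nu=0$. Thus all composition factors extend to $X$. By \cite[I.6.11]{Jan} and Kempf's vanishing theorem, $R^i\ind_{X_mB}^XK$ is $K$ for $i=0$ and is zero for $i>0$. Hence restriction from $\Ext^1_X$ to $\Ext^1_{X_mB}$ is bijective for any two $X$-modules, and the result follows by induction on the composition length.
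\end{proof}

\subsection{Images of root subgroups}
The next lemma is in the spirit of Seitz's analysis of labelled diagrams in \cite{Se91}.

\begin{lemma}\label{lem:root}
Let $\phi:X\to G$ be a homomorphism.
\begin{enumerate}
\item For $\alpha\in\Psi$ we have $\phi(x_\alpha(t))=\prod_\beta x_\beta(c_\beta t^{n_\beta})$ with $c_\beta\in K$, where the product, in a fixed order, is over the roots $\beta\in\Phi$ such that $r(\beta)=n_\beta\alpha$ for a positive integer $n_\beta$.
\item Let $L\ge T_G$ be a Levi subgroup. Suppose that $\Phi_L$ contains every root $\beta$ such that $r(\beta)=p^i\alpha$ for some $\alpha\in\Psi$ and $0\le i<m$. Then $\phi(X_m)\le L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The cocharacter $\phi\circ\alpha^\vee$ contracts $\phi(U_\alpha)$ to the identity. So $\phi(U_\alpha)$ lies in the unipotent radical $R$ of the corresponding parabolic subgroup, which as a variety is a product of root subgroups. The coordinates $f_\beta(t)$ of $\phi(x_\alpha(t))$ are polynomials with $f_\beta(0)=0$ and $f_\beta(\alpha(h)t)=r(\beta)(h)f_\beta(t)$ for $h\in T$. This gives (i).

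(ii) The scheme $L\cap R$ is defined by the vanishing of the coordinates indexed by roots outside $\Phi_L$. Hence $\phi^{-1}(L)\cap U_\alpha$ is either $U_\alpha$, or is defined by $t^n=0$, where $n$ is the least $n_\beta$ with $c_\beta\ne0$ and $\beta\notin\Phi_L$. In the second case $n$ is a power of $p$, because this is a subgroup scheme of $\mathbb G_a$. By hypothesis $n\ge p^m$. So $\phi^{-1}(L)$ contains the $m$-th Frobenius kernels of $T$ and of each $U_\alpha$, and their product is $X_m$ \cite[II.3.2]{Jan}.
\end{proof}

\section{Splitting at a gap}\label{sec:split}

\begin{proposition}\label{prop:split}
Let $m$ be a gap of $\phi:X\to G$. There is a unique homomorphism $\phi':X\to G$ of height less than $p^m/3$ which agrees with $\phi$ on $X_m$. Moreover
\[ \phi=\phi'\cdot(\phi''\circ F^m), \]
where $\phi'':X\to G$ is a homomorphism whose image commutes with $\phi'(X)$ and whose weights lie in $p^\eps\Lambda$. Every $\phi(X)$-stable subspace of $\Lie(G)$ is stable under $\phi'(X)$ and $\phi''(X)$.
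\end{proposition}

\begin{proof}
Put $q=p^m$ and $Q=p^{m+\eps}$. We find a Levi subgroup containing $\phi(X_m)$, and construct $\phi'$ inside it.

\emph{Step 1: decomposing the roots.} For $\beta\in\Phi$ there is a unique expression
\[ r(\beta)=r'(\beta)+Qr''(\beta),\qquad r'(\beta),r''(\beta)\in\Lambda,\quad\|r'(\beta)\|<q/3. \]
If $\beta$, $\gamma$ and $\beta+\gamma$ are roots then $r'(\beta+\gamma)-r'(\beta)-r'(\gamma)$ lies in $Q\Lambda$ and has norm less than $q$, so it vanishes. Also $r'(-\beta)=-r'(\beta)$. Hence $r'$ and $r''$ extend to linear maps $\mathbb Z\Phi\to\Lambda$. Let $L\ge T_G$ be the Levi subgroup with $\Phi_L=\Phi\cap\ker r''$.

Suppose that $r(\beta)=n\alpha$ with $\alpha\in\Psi$ and $n$ a positive integer. The reflection $s_\alpha$ negates $r(\beta)$, so by uniqueness it negates $r''(\beta)$. Thus $r''(\beta)=c\alpha$ with $2c\in\mathbb Z$. Pairing $r'(\beta)=(n-Qc)\alpha$ with $\alpha^\vee$ gives $|n-Qc|<q/6$, and so $c\ge0$. We claim that
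\begin{equation}\label{eq:large}
c\ne0\quad\Longrightarrow\quad n>q/p.
\end{equation}
If $p$ is odd then $n>q/2-q/6\ge q/p$. If $p=2$ then either $Q=2q$, or $\alpha\notin2\Lambda$ and $c$ is an integer. In both cases $Qc\ge q$, so $n>5q/6$. This proves \eqref{eq:large}. By Lemma~\ref{lem:root}(ii), $\phi(X_m)\le L$.

\emph{Step 2: constructing $\phi'$.} Choose a real linear form $\xi$ on $\Lambda$ which is positive on the roots of $B$ and vanishes on no non-zero $r''(\beta)$, $\beta\in\Phi$. The roots $\beta$ with $\xi(r''(\beta))\ge0$ define a parabolic subgroup $P$ with Levi factor $L$. Since $c\ge0$ in Step~1, Lemma~\ref{lem:root}(i) gives $\phi(B)\le P$. So we have a homomorphism
\[ X_mB\xrightarrow{\ \phi\ }P\longrightarrow L\xrightarrow{\ \Ad\ }\GL(\Lie(L)). \]
Its non-zero weights are among the $r(\beta)=r'(\beta)$ with $\beta\in\Phi_L$. By Lemma~\ref{lem:small}(iii) it extends to a representation $\rho$ of $X$. By \ref{F:affine} the image of $\rho$ lies in $\Ad(L)\cong L/Z(L)$, and by \ref{F:ad} $\rho$ lifts to $\phi':X\to[L,L]$.

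The restrictions of $\phi$ and $\phi'$ to $X_m$ differ by a homomorphism $X_m\to Z(L)$. This is trivial, since $Z(L)$ is diagonalisable and $X_m$ has no non-trivial one-dimensional module, by \ref{F:simple}. So $\phi'$ and $\phi$ agree on $X_m$.

\emph{Step 3: the height of $\phi'$.} On $T$ the maps $\phi$ and $\phi'$ agree modulo $Z(L)$, so $\phi'(T)\le T_G$. Let $s$ be the restriction map on characters defined by $\phi'$, and put $\delta=r'-s$ on $\mathbb Z\Phi$. Then $\delta$ vanishes on $\Phi_L$, so it is constant on $W_L$-orbits. Its values lie in $q\Lambda$, since $\phi$ and $\phi'$ agree on the $m$-th Frobenius kernel of $T$. For $\beta\in\Phi$, the character $\sum_{w\in W_L}w\beta$ is orthogonal to the coroots of $L$, and so is killed by $s$. Therefore
\[ \delta(\beta)=\frac1{|W_L|}\sum_{w\in W_L}r'(w\beta). \]
This has norm less than $q$, so it is zero. Hence $s=r'$ on $\Phi$, and $\hgt(\phi')<q/3$.

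\emph{Step 4: commutation.} For $x\in X$ put $c(x)=\phi'(x)^{-1}\phi(x)$. Since $X_m$ is normal in $X$ and $\phi'=\phi$ on $X_m$, the element $c(x)$ centralises the group scheme $\phi'(X_m)$. Let $X$ act on $\End(\Lie(G))$ via $\phi'$. This module has height less than $q$, so by Lemma~\ref{lem:small}(i), $\Ad c(x)$ commutes with $\Ad\phi'(X)$. Thus $y\mapsto[c(x),\phi'(y)]$ is a homomorphism $X\to Z(G)$, and it is trivial since $X$ is perfect. So $c(X)$ commutes with $\phi'(X)$, and consequently $c$ is a homomorphism. It is trivial on $X_m$, so $c=\phi''\circ F^m$ for some $\phi''$. By Step~3 the weights of $\phi''$ are $0$ and the $p^\eps r''(\beta)$.

\emph{Step 5: uniqueness and subspaces.} Suppose that two homomorphisms of height less than $q/3$ agree on $X_m$. By Lemma~\ref{lem:small}(i), the identity map of $\Lie(G)$ intertwines the two actions of $X$. So the homomorphisms agree modulo $Z(G)$, and they are equal since $X$ is perfect. Finally, a $\phi(X)$-stable subspace of $\Lie(G)$ is $\phi'(X_m)$-stable. It is therefore $\phi'(X)$-stable by Lemma~\ref{lem:small}(ii), and hence also $\phi''(X)$-stable.
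\end{proof}

\begin{remark}
Gaps can be read from composition factors. By Steinberg's tensor product theorem, $m$ is a gap if each composition factor of $\Lie(G)$ has highest weight $\lambda'+p^{m+\eps}\lambda''$, with $\lambda',\lambda''$ dominant and $\|\lambda'\|<p^m/3$. In a specific problem this is far more efficient than the general bound $N(G)$.
\end{remark}

We also need to compare the gaps of a product with those of its last factor.

\begin{lemma}\label{lem:shift}
Let $\phi=\phi'\cdot(\psi\circ F^m)$, where $\phi'$ and $\psi$ have commuting images and $\hgt(\phi')<p^m/3$. For $j\ge1$, the integer $m+j$ is a proper gap of $\phi$ if and only if $j$ is a proper gap of $\psi$.
\end{lemma}

\begin{proof}
Let $X\times X$ act on $\Lie(G)$ via $(\phi',\psi)$. If $(\nu',\nu)$ is a weight then so is $(w\nu',\nu)$ for all $w\in W_X$, and the corresponding weights of $\phi$ are $w\nu'+p^m\nu$. For $\eta\in\Lambda$ we have
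\begin{equation}\label{eq:shift}
\|\nu-\eta\|<p^j/3\quad\Longleftrightarrow\quad\|w\nu'+p^m\nu-p^m\eta\|<p^{m+j}/3\ \text{ for all }w\in W_X.
\end{equation}
Indeed, the left side implies $\|\nu-\eta\|\le(p^j-1)/3$ by integrality, which gives the right side. The converse follows by averaging over $W_X$.

Taking $\eta=0$ shows that $\hgt(\psi)<p^j/3$ if and only if $\hgt(\phi)<p^{m+j}/3$. Also, \eqref{eq:shift} shows that if $j$ is a gap of $\psi$ then $m+j$ is a gap of $\phi$. Conversely, let $m+j$ be a gap of $\phi$. As $w$ varies, the points of $p^{m+j+\eps}\Lambda$ nearest to the weights $w\nu'+p^m\nu$ differ in norm by less than $2p^m/3+2p^{m+j}/3\le p^{m+j}$. So they coincide, and by \eqref{eq:shift}, $j$ is a gap of $\psi$.
\end{proof}

\section{Elementary homomorphisms}\label{sec:bound}

For a subspace $E$ of $\mathbb R\Phi$ spanned by roots, let $W_E$ be the Weyl group of $\Phi\cap E$. The projection of $\mathbb R\Phi$ onto $E$ along the fixed space of $W_E$ is
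\[ \pi_E(\beta)=\beta-\frac1{|W_E|}\sum_{w\in W_E}w\beta. \]

\begin{lemma}\label{lem:coeff}
Let $\gamma_1,\dots,\gamma_t$ be roots forming a basis of $E$, and let $\beta\in\Phi$. Then $\pi_E(\beta)=\sum c_j\gamma_j$ with $|c_j|\le\kappa$ for all $j$.
\end{lemma}

\begin{proof}
Fix $j$, and let $E'$ be the span of the $\gamma_i$ with $i\ne j$. By \cite[VI.1.7, Proposition 24]{Bou}, applied twice, $\Phi$ has a base with subsets $I$ and $I\cup\{\delta\}$ which span $E'$ and $E$ respectively. Let $\omega$ be the linear form giving the coefficient of $\delta$. Then $\omega(\gamma_j)$ is a non-zero integer, and $c_j=\omega(\pi_E(\beta))/\omega(\gamma_j)$. If $\beta\in E$ then $\pi_E(\beta)=\beta$ and we are done. Otherwise all the roots $w\beta$ with $w\in W_E$ have the same sign. Then $\omega(\beta)$ and the average of the $\omega(w\beta)$ both lie in $[0,\kappa]$, or both lie in $[-\kappa,0]$. So $|\omega(\pi_E(\beta))|\le\kappa$.
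\end{proof}

\begin{proposition}\label{prop:bound}
An elementary homomorphism $\phi:X\to G$ has height at most $N(G)$.
\end{proposition}

\begin{proof}
For $m\ge1$ let $E_m$ be the span of those $\beta\in\Phi$ such that $r(\beta)=p^i\alpha$ for some $\alpha\in\Psi$ and $0\le i<m$. Let $L_m$ be the Levi subgroup with root system $\Phi\cap E_m$. By Lemma~\ref{lem:root}(ii), $\phi(X_mT)\le L_m$. Put
\[ s_m=r\circ\pi_{E_m},\qquad b_m=\max_{\beta\in\Phi}\|s_m(\beta)\|. \]

We first show that
\begin{equation}\label{eq:gapcrit}
\text{if $b_m<p^m/2$, then $r(\beta)-s_m(\beta)\in p^m\Lambda$ for all $\beta\in\Phi$.}
\end{equation}
Put $z=r(\beta)-s_m(\beta)$. If $\beta\in E_m$ then $z=0$. Otherwise, let $M$ be the sum of the root spaces $\Lie(G)_\gamma$ with $\gamma\in\beta+E_m$. This is an $L_m$-module, and hence an $X_mT$-module. For each such $\gamma$ we have $r(\gamma)=z+s_m(\gamma)$. The sum of these $\gamma$ is fixed by $W_{E_m}$, so is killed by $s_m$. Thus the $T$-weights of $M$ have average $z$, and all lie within distance $b_m$ of $z$. If $V(\lambda)\otimes K_{p^m\nu}$ is a composition factor of $M$, then averaging its weights gives $\|p^m\nu-z\|\le b_m$. As $2b_m<p^m$, the weight $\nu$ is the same for all composition factors. Averaging over $M$ now gives $z=p^m\nu$, which proves \eqref{eq:gapcrit}. In particular,
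\begin{equation}\label{eq:gapcrit2}
\text{if $m\ge1$ and $b_{m+\eps}<p^m/3$, then $m$ is a gap of $\phi$.}
\end{equation}

The subspaces $E_m$ increase with $m$. So we can choose roots $\gamma_1,\dots,\gamma_t$ with $t\le\ell$, and integers $0\le i_1\le\dots\le i_t$, such that $r(\gamma_j)\in p^{i_j}\Psi$ and $\{\gamma_j:i_j<m\}$ is a basis of $E_m$ for every $m$. Lemma~\ref{lem:coeff} gives
\begin{equation}\label{eq:bm}
b_m\le\kappa e\sum_{i_j<m}p^{i_j}.
\end{equation}
For $m>i_t$ the group $L_m$ is independent of $m$, and so contains the image of every Frobenius kernel of $X$. Hence $\phi(X)\le[L_m,L_m]$, which gives $s_m=r$ on $\Phi$ and $b_m=\hgt(\phi)$. Also $t\ge1$, since $\phi$ is non-trivial.

Put $S_j=p^{i_1}+\dots+p^{i_j}$ and $S_0=0$. Suppose that $i_j>\eps$, and set $m=i_j-\eps$. Since $\hgt(\phi)\ge\|r(\gamma_j)\|\ge p^m$ and $\phi$ is elementary, $m$ is not a gap. So \eqref{eq:gapcrit2} and \eqref{eq:bm} give
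\[ p^{i_j}\le3p^\eps b_{i_j}\le3\kappa ep^\eps S_{j-1}\le12\kappa S_{j-1}. \]
This is impossible for $j=1$, so $S_1\le p^\eps$. For $j>1$ the inequality $p^{i_j}\le12\kappa S_{j-1}$ also holds when $i_j\le\eps$, since then $p^{i_j}\le2$. Hence $S_t\le p^\eps(12\kappa+1)^{t-1}$, and
\[ \hgt(\phi)\le\kappa eS_t\le4\kappa(12\kappa+1)^{\ell-1}.\qedhere \]
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and its corollaries}\label{sec:proof}

\subsection{Uniqueness}\label{ss:unique}
Take an admissible expression \eqref{eq:fact} with $k\ge1$, and put $m=m_k$. We claim that $m$ is the largest proper gap of $\phi$ if one exists, and that $m=0$ otherwise.

If $m=0$ then $\phi=\psi_1$ is elementary, and the claim holds. Suppose that $m>0$, and let $\phi'$ be the product of the first $k-1$ terms. The weights of $\phi$ have the form $\nu'+p^m\nu$, where $\|\nu'\|<p^m/3$ and $\nu\in p^\eps\Lambda$ is a weight of $\psi_k$. Some such $\nu$ is non-zero, so $m$ is a proper gap. It is the largest, by Lemma~\ref{lem:shift}, since $\psi_k$ is elementary.

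In particular $k=0$ exactly when $\phi$ is trivial, and otherwise $\phi$ determines $m_k$. If $m_k>0$ then $\phi'$ agrees with $\phi$ on $X_{m_k}$, so $\phi$ determines $\phi'$ by Proposition~\ref{prop:split}, and hence determines $\psi_k$. Uniqueness follows by induction on $k$.

Conjugation by an element of $G$ preserves admissibility. So uniqueness shows that any element centralising $\phi(X)$ centralises each $\psi_i(X)$.

\subsection{Existence}
We use induction on $\hgt(\phi)$. If $\phi$ has no proper gap then it is trivial or elementary, and there is nothing to prove. Otherwise let $m$ be its largest proper gap, and write $\phi=\phi'\cdot(\phi''\circ F^m)$ as in Proposition~\ref{prop:split}. Then $\hgt(\phi')<p^m/3\le\hgt(\phi)$. So $\phi''$ is non-trivial, and it is elementary by Lemma~\ref{lem:shift}.

By induction $\phi'$ has an admissible expression. Its factors commute with $\phi''(X)$, by Section~\ref{ss:unique}. Its last exponent, if positive, is a proper gap of $\phi'$, and is therefore less than $m$. Appending $\phi''\circ F^m$ gives an admissible expression for $\phi$.

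The same induction, with the last assertion of Proposition~\ref{prop:split}, shows that each $\phi(X)$-stable subspace of $\Lie(G)$ is stable under every $\psi_i(X)$. Together with \ref{F:par} and Section~\ref{ss:unique}, this proves (ii). The $\psi_i(X)$ are commuting simple subgroups of the same rank as $X$, so $k\cdot\rank X\le\ell$. Proposition~\ref{prop:bound} completes the proof of (i). \qed

\subsection{Proof of Corollary~\ref{cor:envelope}}
Apply Theorem~\ref{thm:main} to the simply connected central cover of each simple factor of $H$, and let $\widehat H$ be the product of all the resulting groups $\psi_i(X)$. Groups arising from different simple factors of $H$ commute, by two applications of the equality of centralisers in Theorem~\ref{thm:main}(ii). So $\widehat H$ is semisimple. The isogeny $X\to\psi_i(X)$ sends coroots to positive integer multiples of coroots, so $\widehat H$ has height at most $N(G)$.

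The covers are unique up to isomorphism, and isomorphisms preserve Frobenius kernels, heights and gaps. By uniqueness in Theorem~\ref{thm:main}, $\widehat H$ depends only on $H$, and the construction commutes with conjugation. Hence $N_G(H)\le N_G(\widehat H)$. The other statements follow from Theorem~\ref{thm:main}(ii). \qed

\subsection{Proof of Corollary~\ref{cor:finite}}
Let $Y$ be simply connected and semisimple, with maximal torus $T_Y$. For a homomorphism $\tau:T_Y\to T_G\cap[G,G]$, let $Z_\tau$ be the set of homomorphisms $Y\to G$ extending $\tau$. The proof of Lemma~\ref{lem:root}(i) shows that a member of $Z_\tau$ is specified by finitely many coefficients $c_\beta$, one set for each root $\alpha$ of $Y$.

A choice of coefficients defines a member of $Z_\tau$ exactly when the proposed images of the $x_\alpha(t)$ satisfy Steinberg's relations \cite[\S6]{StL} and the resulting image of $\alpha^\vee(t)$ is $\tau(\alpha^\vee(t))$. (The abstract homomorphism so obtained is a morphism on the big cell, hence everywhere.) These conditions are identities between Laurent polynomials in the parameters. Comparing coefficients gives finitely many polynomial equations over $\mathbb F_p$, so $Z_\tau$ is an affine variety. Two members of $Z_\tau$ are $G$-conjugate exactly when they are conjugate under the Levi subgroup $L_\tau=C_G(\tau(T_Y))$.

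The map $\tau$ is determined by the integers $\langle\beta,\tau\circ\alpha^\vee\rangle$ with $\beta\in\Phi$. There are finitely many $Y$ of rank at most $\ell$, and for each there are finitely many $\tau$ for which these integers have absolute value at most $N(G)$. This proves the first statement.

For the second, take $Y=X^k$ with $k\cdot\rank X\le\ell$. Whether the $k$ components of a member of $Z_\tau$ are elementary depends only on $\tau$, and so does the set $A_\tau$ of admissible exponents $(m_1,\dots,m_k)$. By Proposition~\ref{prop:bound}, finitely many $\tau$ give elementary components. Choose one such $\tau$ from each orbit of the Weyl group of $G$. Theorem~\ref{thm:main} now gives the required bijection, with $(Z_j,L_j,A_j)$ running over the triples $(Z_\tau,L_\tau,A_\tau)$. \qed

\begin{remark}
The height condition in the definition of admissibility holds automatically if $p^{m_i-m_{i-1}}\ge6N(G)$ for all $i>1$. So for widely spaced twists, the classification does not depend on the twists.
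\end{remark}

\subsection{Proof of Corollary~\ref{cor:MR}}
Let $H$ be MR. If its central torus $S$ is non-trivial then $H=C_G(S)$ is a Levi subgroup. Otherwise $H$ is semisimple, so $\widehat H=H$ or $\widehat H=G$. In the latter case $\widehat H$ has only one simple factor, and then $\widehat H=H$ by construction, which is absurd. So $H=\widehat H$ has height at most $N(G)$. \qed

\begin{remark}
Each connected component of the scheme of homomorphisms $Y\to G$ contains exactly one conjugacy class with $G$-cr image \cite[Theorem 1.2]{Cot}. So $G$ has finitely many classes of $G$-cr semisimple subgroups of height at most $N(G)$. With Corollary~\ref{cor:MR}, this gives a classification-free proof that a simple group has finitely many classes of maximal connected subgroups, a fact known from \cite{LS04}.
\end{remark}

\section{Finite groups of Lie type}\label{sec:lie}

Put $\Gamma=X^\sigma$ and $q=p^a$. The map $\theta$ commutes with $F$, so $F$ restricts to an automorphism of $\Gamma$. There is a permutation $\gamma\mapsto\gamma'$ of $\Psi$, and there are numbers $q_\gamma\in\{q,pq\}$, such that $\sigma(x_\gamma(t))=x_{\gamma'}(\pm t^{q_\gamma})$. The induced map $\sigma^*$ on $\Lambda$ satisfies
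\[ \sigma^*\gamma'=q_\gamma\gamma,\qquad\langle\sigma^*\nu,\gamma^\vee\rangle=q_\gamma\langle\nu,\gamma'^\vee\rangle. \]
In particular $\|\sigma^*\nu\|\ge q\|\nu\|$. Similarly $\|\theta^*\nu\|\le c_\theta\|\nu\|$, where $c_\theta=p\le3$ if $\theta$ is a special isogeny and $c_\theta=1$ otherwise. The irreducible $K\Gamma$-modules are the restrictions of the $V(\lambda)$ with $\langle\lambda,\alpha^\vee\rangle<q_\alpha$ for all simple $\alpha$ \cite[\S13]{St68}.

\subsection{Comparing cohomology}
Results of the following kind originate in \cite{CPSK}. We need constants independent of $X$, and we obtain them by the filtration method of Bendel, Nakano and Pillen \cite{BNP}, extended to twisted groups in \cite{BNPPSS}.

\begin{proposition}\label{prop:coh}
Let $M$ be an $X$-module.
\begin{enumerate}
\item If $\hgt(M)<q-1$ then $M^\Gamma=M^X$.
\item If $\hgt(M)<(q-1)/2$ then every $\Gamma$-submodule of $M$ is an $X$-submodule.
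\item Suppose that $\hgt(M)<q/4-1$ and, if $p=2$, that the weights of $M$ lie in $2\Lambda$. Then restriction $H^1(X,M)\to H^1(\Gamma,M)$ is bijective.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (ii) follows from (i) exactly as in Lemma~\ref{lem:small}.

Since $X/\Gamma$ is affine, $H^n(\Gamma,M)\cong H^n(X,M\otimes\ind_\Gamma^XK)$. The infinite-dimensional module $\ind_\Gamma^XK$ has an ascending filtration with sections $H^0(\nu)\otimes(W(\nu)^*\circ\sigma)$, one for each dominant weight $\nu$, beginning with $\nu=0$ \cite{BNP,BNPPSS}. So it suffices to show that, for $\nu\ne0$,
\begin{equation}\label{eq:van}
H^n\big(X,M\otimes H^0(\nu)\otimes(W(\nu)^*\circ\sigma)\big)=0,
\end{equation}
for $n=0$ in case (i), and for $n=0,1$ in case (iii).

By Kempf's theorem, the group in \eqref{eq:van} equals $H^n(B,M\otimes K_\nu\otimes(W(\nu)^*\circ\sigma))$. Let $B_\sigma$ be the scheme-theoretic kernel of $\sigma$ on $B$. The Lyndon--Hochschild--Serre spectral sequence for $B_\sigma$ has
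\[ E_2^{i,j}=\Ext^i_B(W(\nu),N_j),\qquad\text{where }N_j\circ\sigma=H^j(B_\sigma,M\otimes K_\nu). \]

We need two facts about a weight $\eta$. First, $\Hom_B(W(\nu),K_\eta)\ne0$ implies $\eta=\nu$. Secondly, $\Ext^1_B(W(\nu),K_\eta)\ne0$ implies $\|\nu\|\le\|\eta\|$. For the second, note that the group vanishes for dominant $\eta$ \cite[II.4.13]{Jan}. Otherwise take a simple root $\alpha$ with $\langle\eta,\alpha^\vee\rangle<0$, and let $P_\alpha$ be the corresponding minimal parabolic subgroup. Then $\ind_B^{P_\alpha}K_\eta=0$, so the group is $\Hom_{P_\alpha}(W(\nu),R^1\ind_B^{P_\alpha}K_\eta)$. If this is non-zero then $\nu$ is a weight of the second module, and so lies on the segment from $\eta$ to $s_\alpha\eta$ \cite[II.5.2]{Jan}.

Suppose that $E_2^{i,0}\ne0$ with $i\le1$. Then $\sigma^*\eta=\mu+\nu$ for some weight $\mu$ of $M$ and some $\eta$ with $\|\eta\|\ge\|\nu\|\ge1$. This gives $\|\mu\|\ge(q-1)\|\eta\|\ge q-1$, contrary to hypothesis. This proves (i), and for (iii) it remains to consider $E_2^{0,1}$.

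The unipotent part of $B_\sigma$ is the product of the kernels of $\sigma$ on root subgroups. A homomorphism from it to $\mathbb G_a$ is determined by its restrictions to these. So the weights of its first cohomology with trivial coefficients have the form $p^j\gamma$, with $\gamma\in\Psi$ and $1\le p^j<q_\gamma$. Hence if $E_2^{0,1}\ne0$ then $\sigma^*\nu=\mu+\nu+p^j\gamma$ for some weight $\mu$ of $M$. Equivalently,
\[ \sigma^*y=\mu+\nu,\qquad\text{where }y=\nu-p^{-i}\gamma'\text{ and }i\ge1. \]
If $y=0$ then $p=2$, $i=1$ and $\mu=-\gamma'/2\notin2\Lambda$, contrary to hypothesis. So $y\ne0$, and we claim that $\|y\|\ge\|\nu\|/4$. If $\|\nu\|\ge2$, this follows from $\|p^{-i}\gamma'\|\le3/2$. If $\|\nu\|=1$ then $X$ is not of type $G_2$, so $\|\gamma'\|=2$. Then $\|y\|\ge1/3$ if $p^i\ge3$, while $\|y\|\ge1/2$ if $p^i=2$, since $2y\in\Lambda$. This proves the claim. Therefore $\|\mu\|\ge(q/4-1)\|\nu\|\ge q/4-1$, a contradiction.
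\end{proof}

\subsection{Extending modules}

\begin{lemma}\label{lem:dim}
If $\lambda$ is $p$-restricted then $\dim V(\lambda)\ge\|\lambda\|+1$.
\end{lemma}

\begin{proof}
Let $\alpha_j$ be the simple roots, let $a_j=\langle\lambda,\alpha_j^\vee\rangle$, and let $\sum c_j\alpha_j^\vee$ be the highest coroot. Then $\|\lambda\|=\sum_{j\in J}c_ja_j$, where $J=\{j:a_j>0\}$. The highest coroot is reached from a simple coroot by adding one simple coroot at a time, so at least $\sum_Jc_j$ positive roots $\gamma$ have $\langle\lambda,\gamma^\vee\rangle>0$. The weights $s_\gamma\lambda$, together with $\lambda$, give at least $1+\sum_Jc_j$ vertices of the weight polytope.

For $j\in J$ the segment from $\lambda$ to $s_{\alpha_j}\lambda$ is an edge of the polytope. As $a_j<p$, it has $a_j-1$ weights of $V(\lambda)$ in its interior. These edges lie in distinct $W_X$-orbits, since their midpoints are distinct and dominant. The orbit of the $j$-th edge has at least as many members as there are positive roots in $W_X\alpha_j$. In every root system this number is at least $c_j$. So there are at least $\sum_Jc_j(a_j-1)$ further weights.
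\end{proof}

The next proof uses cyclic shifts of $p$-adic digits. These are used for the cohomology of irreducible modules by Parshall, Scott and Stewart \cite{PSS}.

\begin{proposition}\label{prop:module}
Let $V$ be a non-zero $K\Gamma$-module with $a(p-1)\ge40\dim V$. Then for some $n\ge0$, the $\Gamma$-module $V\circ F^{-n}$ is the restriction of an $X$-module of height at most $q/10$.
\end{proposition}

\begin{proof}
A composition factor $S$ of $V$ is the restriction of $\bigotimes_{i=0}^aV(\lambda_i)^{[i]}$ for certain $p$-restricted weights $\lambda_i$. By Lemma~\ref{lem:dim}, $\sum_i\|\lambda_i\|<\dim S$. Since $\theta F^a$ is the identity on $\Gamma$, for $1\le m\le a$ the module $S\circ F^{-m}$ is the restriction of
\[ S_m=\bigotimes_{i\ge m}V(\lambda_i)^{[i-m]}\otimes\bigotimes_{i<m}\big(V(\lambda_i)\circ\theta\big)^{[a+i-m]}. \]
For fixed $i$, the Frobenius exponent here takes each of the values $0,\dots,a-1$ once as $m$ varies. Summing over all composition factors $S$, we get
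\[ \sum_{m=1}^a\sum_S\hgt(S_m)\le c_\theta\,\frac{q-1}{p-1}\,\dim V. \]
So there is an $m$ such that every $S_m$ has height at most $c_\theta q/40$.

If $p$ is odd, put $n=m$. If $p=2$, put $n=m-1$ and replace each $S_m$ by $S_m^{[1]}$. In both cases, each composition factor of $V\circ F^{-n}$ is the restriction of an $X$-module which has height at most $q/10$, and has its weights in $2\Lambda$ if $p=2$.

We show by induction on length that any $\Gamma$-module with such composition factors is the restriction of an $X$-module with the same two properties. Suppose that a submodule and the corresponding quotient extend to such $X$-modules $M'$ and $M''$. Since $q>a(p-1)\ge40$, the module $\Hom_K(M'',M')$ has height at most $q/5<q/4-1$. By Proposition~\ref{prop:coh}(iii), every extension of $M''$ by $M'$ over $\Gamma$ comes from one over $X$. This completes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lie}}
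Since $q>80$, the group $\Gamma$ is perfect and has trivial Schur multiplier \cite[\S6.1]{GLS}. So $\phi$ lifts uniquely to the simply connected cover of $[G,G]$, and we may treat its simple factors separately. Thus we may assume that $G$ is simple. By \ref{F:ad} and the perfectness of $\Gamma$, we may also replace $G$ by any centrally isogenous group.

If $G$ is classical, take it to be $\SL(V)$, $\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$. If $G$ is exceptional, take it to be a subgroup of $E_8$, and put $V=\Lie(E_8)$. The subgroups $A_1E_7$, $A_2E_6$ and $G_2F_4$ are maximal connected subgroups of $E_8$ in every characteristic \cite{LS04}. So we may assume that $G=C_{E_8}(Y)^\circ$ for some subgroup $Y$. In all cases $\dim V=d(G)$.

Regard $V$ as a $\Gamma$-module via $\phi$. By Proposition~\ref{prop:module}, there is a least $n\ge0$ such that $\phi\circ F^{-n}$ extends to a representation $\rho:X\to\GL(V)$ of height at most $q/10$. By Proposition~\ref{prop:coh}(i), any tensor of degree at most $3$ on $V$ which is fixed by $\Gamma$ is fixed by $X$, and the same holds for quadratic forms. Applying the same result to the identity map between two such extensions shows that $\rho$ is unique.

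We claim that $\rho(X)\le G$. In the classical case, $\rho(X)$ is perfect and connected, and preserves the alternating or quadratic form if there is one. In the exceptional case $\rho(X)$ preserves the Lie bracket, and so lies in $\mathrm{Aut}(V)^\circ=E_8$ \cite{St61}. It also commutes with each element of $Y$, viewed in $\End(V)$. So it lies in $G$, as claimed.

Put $\hat\phi=\rho\circ F^n$. This extends $\phi$. The uniqueness of $n$ and $\rho$ shows that $\phi\mapsto\hat\phi$ commutes with conjugation, and in particular $\phi(\Gamma)$ and $\hat\phi(X)$ have the same centraliser. Finally, $\Lie(G)\subseteq\End(V)$ has height at most $q/5<(q-1)/2$ under $\rho$. By Proposition~\ref{prop:coh}(ii), the groups $\phi(\Gamma)=\rho(\Gamma)$ and $\hat\phi(X)=\rho(X)$ stabilise the same subspaces of $\Lie(G)$. By \ref{F:par} they have the same parabolic and Levi overgroups. \qed

\section{Sharpness}\label{sec:examples}

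Let $p=3$ and $X=\SL_2$, identify $\Lambda$ with $\mathbb Z$, and put $A_i=V(1)^{[i]}$. The Weyl module $W(3)$ is a non-split extension of $A_1$ by $A_0$. Twisting and dualising gives non-split extensions between $A_i$ and $A_{i+1}$ in both directions, and $\Ext^1_X(A_i,A_j)=0$ unless $|i-j|=1$ \cite{Cl}.

We use the following observation. Suppose that every composition factor of an $(X\times X)$-module has dimension $2$. Then each is trivial for one of the two copies of $X$. By the K\"unneth formula there are no non-split extensions between factors of the two kinds. So if the module is indecomposable, one copy of $X$ acts trivially.

\begin{example}
The strict bound $p^m/3$ in Proposition~\ref{prop:split} cannot be relaxed. Let $V=W(3)^{[m-1]}$, giving $\phi:X\to\SL(V)$. The weights of $\phi$ are $3^{m-1}$ times $0,\pm2,\pm4,\pm6$, so they lie at distance at most $3^m/3$ from $3^m\mathbb Z$. Suppose that $\phi=\phi'\cdot(\phi''\circ F^m)$, with commuting images and $\hgt(\phi')\le3^m/3$. Then $\phi'$ is non-trivial since $\phi$ is non-trivial on $X_m$, and $\phi''$ is non-trivial since $\hgt(\phi)=2\cdot3^m$. By the observation, $V$ is irreducible for $X\times X$, and so is a tensor product of two $2$-dimensional modules. But then $-1\in X$ acts trivially via $\phi$, which is false.
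\end{example}

\begin{example}\label{ex:string}
Let $V$ be an extension of $\bigoplus_{i\text{ even}}A_i$ by $\bigoplus_{i\text{ odd}}A_i$, where $0\le i<n$, whose class has a non-zero component for each adjacent pair. Then $V$ is indecomposable of dimension $2n$. The image $H$ of $X$ in $G=\SL(V)$ has height $2\cdot3^{n-1}$. Suppose that $H$ is twisted diagonal in a commuting product of subgroups of type $A_1$ with the same parabolic overgroups. This product has the same submodules as $H$ on $V$, so by the observation it equals $H$. Hence the bound in Theorem~\ref{thm:main}(i) and Corollary~\ref{cor:envelope} must be at least $2\cdot3^{(\ell-1)/2}$ for $G=\SL_{2n}$.
\end{example}

\begin{example}\label{ex:band}
Let $\Gamma=\SL_2(3^a)$ with $a\ge4$ even, and index the $\Gamma$-modules $A_i$ by $\mathbb Z/a\mathbb Z$. The module $W(3)$ remains non-split on $\Gamma$, by Proposition~\ref{prop:coh}(ii). So we can form a $\Gamma$-module $V$ as in Example~\ref{ex:string}, now linking all cyclically adjacent pairs. Here $\dim V=2a=a(p-1)$.

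Suppose that $\Gamma\to\SL(V)$ extends to $X$ with the same parabolic overgroups, and hence the same submodules. Then the $X$-composition factors of $V$ are modules $A_{n_i}$ with $n_i\equiv i\pmod a$, and cyclically adjacent ones are linked by non-split subquotients. This forces $n_{i+1}=n_i+1$ for all $i\in\mathbb Z/a\mathbb Z$, which is impossible. So Theorem~\ref{thm:lie} fails if $40$ is replaced by $1$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BNPPSS} C.~P. Bendel, D.~K. Nakano, B.~J. Parshall, C. Pillen, L.~L. Scott and D.~I. Stewart, \emph{Bounding extensions for finite groups and Frobenius kernels}, arXiv:1208.6333.

\bibitem{BNP} C.~P. Bendel, D.~K. Nakano and C. Pillen, \emph{On the vanishing ranges for the cohomology of finite groups of Lie type}, Int. Math. Res. Not. (2011), 2817--2866.

\bibitem{Bou} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres IV--VI, Hermann, 1968.

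\bibitem{Cl} E. Cline, \emph{$\mathrm{Ext}^1$ for $\mathrm{SL}_2$}, Comm. Algebra \textbf{7} (1979), 107--111.

\bibitem{CPSK} E. Cline, B. Parshall, L. Scott and W. van der Kallen, \emph{Rational and generic cohomology}, Invent. Math. \textbf{39} (1977), 143--163.

\bibitem{Con} B. Conrad, \emph{Reductive group schemes}, Autour des sch\'emas en groupes I, Panor. Synth\`eses 42/43, Soc. Math. France, 2014.

\bibitem{Cot} S. Cotner, \emph{Hom schemes for algebraic groups}, arXiv:2309.16458.

\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem{Jan} J.~C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{LS96} M.~W. Liebeck and G.~M. Seitz, \emph{Reductive subgroups of exceptional algebraic groups}, Mem. Amer. Math. Soc. \textbf{121} (1996), no.~580.

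\bibitem{LS98} M.~W. Liebeck and G.~M. Seitz, \emph{On the subgroup structure of exceptional groups of Lie type}, Trans. Amer. Math. Soc. \textbf{350} (1998), 3409--3482.

\bibitem{LS03} M.~W. Liebeck and G.~M. Seitz, \emph{Variations on a theme of Steinberg}, J. Algebra \textbf{260} (2003), 261--297.

\bibitem{LS04} M.~W. Liebeck and G.~M. Seitz, \emph{The maximal subgroups of positive dimension in exceptional algebraic groups}, Mem. Amer. Math. Soc. \textbf{169} (2004), no.~802.

\bibitem{LST} A.~J. Litterick, D.~I. Stewart and A.~R. Thomas, \emph{Complete reducibility and subgroups of exceptional algebraic groups}, arXiv:2209.11310.

\bibitem{LT18} A.~J. Litterick and A.~R. Thomas, \emph{Complete reducibility in good characteristic}, Trans. Amer. Math. Soc. \textbf{370} (2018), 5279--5340.

\bibitem{LT} A.~J. Litterick and A.~R. Thomas, \emph{Complete reducibility in bad characteristic}, arXiv:2304.08388.

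\bibitem{PSS} B.~J. Parshall, L.~L. Scott and D.~I. Stewart, \emph{Shifted generic cohomology}, Compos. Math. \textbf{149} (2013), 1765--1788.

\bibitem{Ri} R.~W. Richardson, \emph{Affine coset spaces of reductive algebraic groups}, Bull. London Math. Soc. \textbf{9} (1977), 38--41.

\bibitem{Se91} G.~M. Seitz, \emph{Maximal subgroups of exceptional algebraic groups}, Mem. Amer. Math. Soc. \textbf{90} (1991), no.~441.

\bibitem{Se97} G.~M. Seitz, \emph{Abstract homomorphisms of algebraic groups}, J. London Math. Soc. \textbf{56} (1997), 104--124.

\bibitem{ST} G.~M. Seitz and D.~M. Testerman, \emph{Extending morphisms from finite to algebraic groups}, J. Algebra \textbf{131} (1990), 559--574.

\bibitem{St61} R. Steinberg, \emph{Automorphisms of classical Lie algebras}, Pacific J. Math. \textbf{11} (1961), 1119--1129.

\bibitem{St68} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

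\bibitem{StL} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.

\bibitem{StG2} D.~I. Stewart, \emph{The reductive subgroups of $G_2$}, J. Group Theory \textbf{13} (2010), 117--130.

\bibitem{StF4} D.~I. Stewart, \emph{The reductive subgroups of $F_4$}, Mem. Amer. Math. Soc. \textbf{223} (2013), no.~1049.

\end{thebibliography}

\end{document}
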